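\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cconv}{\overline{conv}}

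\begin{document}

\title{Non-Euclidean maximal norms on the Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46B04; Secondary: 46B03, 46C15, 22D12.}
\keywords{Mazur's rotation problem, maximal norms, convex-transitivity, uniformly bounded representations}

\begin{abstract}
We show that $\ell_2$ has equivalent maximal norms that are not Euclidean. In fact, $\GL(\ell_2)$ has infinitely many conjugacy classes of maximal bounded subgroups. This solves a problem of Ferenczi--Rosendal that arose from Mazur's rotation problem. Given $\varepsilon>0$, the norm can be chosen so that the closed convex hull of the orbit of every unit vector contains the ball of radius $1-\varepsilon$, and so that the space contains an almost isometric copy of any prescribed finite-dimensional space, or of any prescribed renorming of $\ell_2$.
\end{abstract}

\maketitle

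\section{Introduction}

\subsection{Homogeneous Banach spaces}

The scalar field $\F$ is either $\R$ or $\mathbb{C}$. For a Banach space $X$, we write $B_X$ and $S_X$ for its closed unit ball and unit sphere, $\GL(X)$ for its group of bounded invertible operators, and $\Iso(X)$ for its group of surjective linear isometries. The space is \textit{transitive} if $S_X$ is a single orbit of $\Iso(X)$, and \textit{almost transitive} if the orbits are dense in $S_X$. Mazur's \textit{rotation problem} asks whether a separable transitive Banach space must be a Hilbert space. It is open even for spaces already known to be isomorphic to a Hilbert space; this case is called the \textit{isometric part} of the problem. Surveys can be found in \cite{BR,CFR}.

\smallskip

A common approach is to vary the homogeneity assumption and look for new examples. Fra\"iss\'e Banach spaces \cite{FLMT} and guarded Fra\"iss\'e Banach spaces \cite{CdRD} are two such variations. De Rancourt--Fakhoury \cite{dRF} recently found guarded Fra\"iss\'e renormings of $\ell_p$, $p>3$, which owe this property to the scarcity of their isometric embeddings. Here we look for renormings with an abundance of isometries, and we do so on the Hilbert space itself.

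\medskip

\subsection{Maximality and related notions}

The following weakenings of transitivity are classical; see \cite[Chapter 9]{Rol}.

\begin{definition}[Pe\l czy\'nski--Rolewicz]
The norm of $X$ is \textit{maximal} if no equivalent norm has an isometry group strictly containing $\Iso(X)$. It is \textit{convex-transitive} if $\cconv(\Iso(X)x)=B_X$ for every $x\in S_X$.
\end{definition}

\noindent One has the implications
\[
\text{transitive}\implies\text{almost transitive}\implies\text{convex-transitive}\implies\text{maximal},
\]
and the middle one is an equivalence for reflexive spaces (see \cite{BR}). For $0<\varepsilon<1$, we call $X$ \textit{$\varepsilon$-convex-transitive} if $\cconv(\Iso(X)x)\supseteq(1-\varepsilon)B_X$ for every $x\in S_X$.

\smallskip

A subgroup $G\le\GL(X)$ is \textit{bounded} if $\sup_{g\in G}\|g\|<\infty$. In that case it preserves the equivalent norm $\sup_{g\in G}\|gx\|$. So a norm is maximal exactly when its isometry group is a maximal bounded subgroup of $\GL(X)$. In finite dimension every bounded group preserves an inner product, and the maximal bounded subgroups are the conjugates of the unitary (or orthogonal) group. In infinite dimension, Ferenczi--Rosendal \cite{FR13} found a superreflexive space with no equivalent maximal norm. Dilworth--Randrianantoanina \cite{DR} found bounded subgroups of $\GL(\ell_p)$, $1<p\neq2<\infty$, that lie in no maximal one. The Hilbert space has resisted; see \cite[Problem 1]{FR17} and \cite[Problem 1.2]{DR}.

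\begin{problem}[Ferenczi--Rosendal]\label{pb}
Is every equivalent maximal norm on a Hilbert space Euclidean, that is, induced by an inner product?
\end{problem}

\noindent A positive answer would have settled the isometric part of Mazur's problem. Bounded subgroups of $\GL(\ell_2)$ that preserve no equivalent inner product have been known since Ehrenpreis--Mautner \cite{EM}, and the bounded groups containing one such example are analysed in \cite{FR17}. The difficulty is that an increasing union of bounded groups can be unbounded, so Zorn's lemma does not place these examples inside maximal ones. We will build groups with orbits so large that all their bounded overgroups obey a common bound.

\medskip

\subsection{Norms of constant width}

The construction takes place in a class of normed spaces that we now introduce. By a \textit{form} on a vector space $V$ we mean a function $k(x)=\langle x,x\rangle$, where $\langle\cdot,\cdot\rangle$ is a positive semidefinite inner product. It is \textit{definite} if it vanishes only at $0$. Forms are ordered pointwise and carry the topology of pointwise convergence. By polarization and Tychonoff's theorem, the forms lying below a given function make up a compact set.

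\smallskip

If $V$ is normed and $C>1$, we put $N(x)=\|x\|^2$ and
\[
\K_C(V)=\{k \text{ a form on } V\mid k\le N\le Ck\}.
\]
This is a compact convex set. A Banach space $V$ is isomorphic to a Hilbert space if and only if $\K_C(V)\neq\varnothing$ for some $C$.

\begin{definition}
A normed space $V$ has \textit{constant width $C$} if for every $x\in V$ there are $k,k'\in\K_C(V)$ with $k(x)=N(x)=Ck'(x)$. A nonempty set $K$ of definite forms on a vector space is \textit{$C$-bounded} if $k\le Ck'$ for all $k,k'\in K$.
\end{definition}

\noindent The set $\K_C(V)$ is $C$-bounded whenever it is nonempty. Constant width says that it attains the extreme ratio $C$ in every direction.

\medskip

\subsection{Results}

We answer Problem \ref{pb} negatively in Theorem \ref{thm:Main} and Corollary \ref{cor:Answer}. The proof combines two operations, neither of which increases the constant $C$. The first turns a family of forms into a norm.

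\begin{theorem}\label{thm:Completion}
Let $K$ be a $C$-bounded set of forms on a vector space $V$. Then $V$ has a norm of constant width $C$ such that $K\subseteq\K_C(V)$, and such that every linear bijection $g\colon V\to V$ with $\{k\circ g\mid k\in K\}=K$ is an isometry.
\end{theorem}

\begin{corollary}\label{cor:Approx}
Let $Y$ be isomorphic to a Hilbert space and let $\varepsilon>0$. For every sufficiently large $C$, there is an $\Iso(Y)$-invariant norm $\|\cdot\|$ of constant width $C$ on $Y$ with $(1+\varepsilon)^{-1}\|\cdot\|_Y\le\|\cdot\|\le(1+\varepsilon)\|\cdot\|_Y$.
\end{corollary}

\noindent Theorem \ref{thm:Completion} is modelled on the classical fact that a bounded subset of Euclidean space lies in a body of constant width with the same diameter \cite{Egg}. Its proof is in the spirit of the two-sided regularization of Lasry--Lions \cite{LL}. In a related direction, Fang--Hu--Bao--Liu \cite{FHBL} recently obtained invariant norms whose moduli of convexity and smoothness are both of power type $2$. What we need is the exact preservation of $C$.

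\smallskip

The second operation adds an isometry that moves one given unit vector towards another, as seen through a contractive projection. All group actions below are linear.

\begin{theorem}\label{thm:Extension}
Let $V$ be a separable normed space of constant width $C>16$, let $\Gamma$ be a countable group acting on $V$ by isometries, and let $d,e\in S_V$. Then there exist a separable normed space $V'$ of constant width $C$ containing $V$ isometrically, an isometric action of the free product $\Gamma*\langle s\rangle\cong\Gamma*\mathbb{Z}$ on $V'$ extending the action of $\Gamma$ on $V$, and a norm-one projection $P\colon V'\to V$ commuting with $\Gamma$, such that
\[
P(sd)=\Bigl(1-\frac{4}{\sqrt C}\Bigr)e.
\]
\end{theorem}

\noindent The idea of enlarging a space repeatedly in order to gain isometries goes back to Lusky \cite{Lus}, whose construction gives no control on the isomorphism type. The use of trees to produce uniformly bounded representations comes from work such as that of Pytlik--Szwarc \cite{PS} and Bo\.zejko \cite{Boz}.

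\smallskip

Iterating Theorem \ref{thm:Extension} gives our main result. Write $\Emb_{1+\varepsilon}(Y,X)$ for the set of linear maps $j\colon Y\to X$ with $(1+\varepsilon)^{-1}\|y\|\le\|jy\|\le(1+\varepsilon)\|y\|$ for all $y\in Y$.

\begin{theorem}\label{thm:Main}
Let $Y\neq\{0\}$ be a Banach space that is finite-dimensional or isomorphic to $\ell_2$, let $\Gamma\le\Iso(Y)$ be countable, and let $0<\varepsilon<1$. There is a Banach space $X$ isomorphic to $\ell_2$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The norm of $X$ is maximal.
\item $X$ is $\varepsilon$-convex-transitive.
\item There are $j\in\Emb_{1+\varepsilon}(Y,X)$ and a homomorphism $\rho\colon\Gamma\to\Iso(X)$ with $\rho(\gamma)j=j\gamma$ for all $\gamma\in\Gamma$. Moreover, $j(Y)$ is the range of a projection of norm at most $1+\varepsilon$ that commutes with $\rho(\Gamma)$.
\end{enumerate}
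\end{theorem}

\noindent In particular, every uniformly bounded representation of a countable group on $\ell_2$ is similar to a direct summand of one whose image lies in a maximal bounded subgroup of $\GL(\ell_2)$.

\begin{corollary}\label{cor:Answer}
The space $\ell_2$, real or complex, has an equivalent maximal norm that is not Euclidean. Moreover, $\GL(\ell_2)$ has infinitely many conjugacy classes of maximal bounded subgroups.
\end{corollary}

We do not obtain exact convex-transitivity, since our bound on the distance from $X$ to $\ell_2$ tends to infinity as $\varepsilon\to0$. The existence of a non-Euclidean almost transitive renorming of $\ell_2$ is therefore left open, as is Mazur's problem itself.

\smallskip

Theorem \ref{thm:Completion} and Corollary \ref{cor:Approx} are proved in Section \ref{sec:2}, and Theorem \ref{thm:Extension} in Section \ref{sec:3}. Section \ref{sec:4} contains the proofs of Theorem \ref{thm:Main} and Corollary \ref{cor:Answer}.

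\bigskip

\section{Completion results}\label{sec:2}

We prove Theorem \ref{thm:Completion} in four steps. The inequality $k\le Ck'$ survives convex combinations and pointwise limits in each variable. So the closed convex hull of $K$ is again $C$-bounded, and it is preserved by every linear bijection preserving $K$. We may therefore assume that $K$ is convex and compact.

\smallskip

Let $L$ be the set of all forms $l$ such that
\[
l\ge k\ \text{ for some }k\in K,\qquad\text{and}\qquad l\le Ck'\ \text{ for all }k'\in K.
\]
This set contains $K$, and it is compact because $K$ is. Define
\[
N(x)=\max_{l\in L}l(x),\qquad \|x\|=N(x)^{1/2}.
\]

\begin{step}\label{s1}
The function $\|\cdot\|$ is a norm, invariant under every linear bijection preserving $K$, and $K\subseteq L\subseteq\K_C(V)$.
\end{step}

\begin{proof}
It is a pointwise finite supremum of norms, and a linear bijection preserving $K$ preserves $L$. If $l\in L$ and $k\in K$ satisfy $k\le l$, then $l\le N\le Ck\le Cl$.
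\end{proof}

Fix $x\in V$. By Step \ref{s1}, some element of $\K_C(V)$ takes the value $N(x)$ at $x$. We must find one that takes the value $N(x)/C$.

\smallskip

Let $\mathcal P$ be the convex set of finitely supported probability measures on $K\times V$. We denote the generic point of $K\times V$ by $(\kappa,v)$, and the expectation under $\pi\in\mathcal P$ by $\E_\pi$. Put $\mathcal P_0=\{\pi\in\mathcal P\mid\E_\pi v=0\}$. For every form $l$,
\begin{equation}\label{eq:var}
\E_\pi\, l(y+tv)=l(y)+|t|^2\,\E_\pi\, l(v)\qquad(\pi\in\mathcal P_0,\ y\in V,\ t\in\F).
\end{equation}
For $k\in K$ and $\pi\in\mathcal P_0$, set
\[
F(k,\pi)=C\,\E_\pi\,\kappa(x+v)-\E_\pi\, k(v).
\]
This function is affine in each variable and continuous in $k$.

\begin{step}\label{s2}
For every $k\in K$, we have $\inf_{\pi\in\mathcal P_0}F(k,\pi)\le N(x)$.
\end{step}

\begin{proof}
For $y\in V$, let
\[
q(y)=\inf\bigl\{\E_\pi\,(C\kappa-k)(v)\ \big|\ \pi\in\mathcal P,\ \E_\pi v=y\bigr\}.
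\]
Since $K$ is $C$-bounded, $q\ge0$. Dirac measures show that $q\le Ck'-k$ for every $k'\in K$. Mixing measures shows that $q$ is convex, and rescaling $v$ shows that $q(ty)=|t|^2q(y)$. Hence $\sqrt q$ is the Minkowski functional of the convex, balanced and absorbing set $\{q\le1\}$, so it is a seminorm.

By the Hahn--Banach theorem, there is a linear functional $f$ with $|f|^2\le q$ and $|f(x)|^2=q(x)$. Then $k+|f|^2\in L$, and so $k(x)+q(x)\le N(x)$. Finally, \eqref{eq:var} gives
\[
k(x)+q(x)=\inf_{\pi\in\mathcal P_0}\bigl(k(x)+\E_\pi\,(C\kappa-k)(x+v)\bigr)=\inf_{\pi\in\mathcal P_0}F(k,\pi).\qedhere
\]
\end{proof}

\begin{step}\label{s3}
For every $\eta>0$, there is $\pi\in\mathcal P_0$ such that $F(k,\pi)\le N(x)+\eta$ for all $k\in K$.
\end{step}

\begin{proof}
This is the usual minimax argument. By Step \ref{s2} and compactness, there are $\pi_1,\dots,\pi_n\in\mathcal P_0$ such that each $k\in K$ satisfies $F(k,\pi_i)<N(x)+\eta$ for some $i$. Thus the compact convex set
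\[
\bigl\{\bigl(F(k,\pi_i)-N(x)-\eta\bigr)_{i\le n}\ \big|\ k\in K\bigr\}\subseteq\R^n
\]
misses $[0,\infty)^n$. Separating these two sets, we get $\lambda_1,\dots,\lambda_n\ge0$ with sum $1$ such that $\sum_i\lambda_iF(k,\pi_i)\le N(x)+\eta$ for all $k\in K$. Take $\pi=\sum_i\lambda_i\pi_i$.
\end{proof}

The next step completes the proof of Theorem \ref{thm:Completion}.

\begin{step}
There is $k'\in\K_C(V)$ with $Ck'(x)=N(x)$.
\end{step}

\begin{proof}
Fix $\eta>0$, take $\pi$ from Step \ref{s3}, and put $\sigma=\min_{k\in K}\E_\pi\, k(v)$. On $V\oplus\F$, define
\[
Q(y,t)=C\,\E_\pi\,\kappa(y+tv)-\sigma|t|^2.
\]
Each $l\in L$ satisfies $l\le C\kappa$ for all $\kappa\in K$, and also $\E_\pi\, l(v)\ge\sigma$. So by \eqref{eq:var},
\[
l(y)=\E_\pi\, l(y+tv)-|t|^2\,\E_\pi\, l(v)\le Q(y,t).
\]
Therefore $Q(y,t)\ge N(y)\ge0$. Being a nonnegative difference of forms, $Q$ is a form. A quotient of a Hilbertian seminorm is Hilbertian, so $u(y)=\inf_{t\in\F}Q(y,t)$ is a form on $V$. It satisfies
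\[
N(y)\le u(y)\le Q(y,0)=C\,\E_\pi\,\kappa(y)\le CN(y),
\]
which means that $u/C\in\K_C(V)$. Moreover,
\[
N(x)\le u(x)\le Q(x,1)=\max_{k\in K}F(k,\pi)\le N(x)+\eta.
\]
Since $\K_C(V)$ is compact, we may take for $k'$ a cluster point of the forms $u/C$ as $\eta\to0$.
\end{proof}

Here and in the next section, we use the elementary inequality
\begin{equation}\label{eq:young}
|\alpha+\beta|^2\le\frac{|\alpha|^2}{\theta}+\frac{|\beta|^2}{1-\theta}\qquad(\alpha,\beta\in\F,\ 0<\theta<1).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:Approx}]
Write $N_Y=\|\cdot\|_Y^2$, and fix $D>1$ and $h\in\K_D(Y)$. Let $C\ge16D$ and $\theta=D/C$. The set $K=\K_C(Y)$ is $C$-bounded and $\Iso(Y)$-invariant. Let $N$ be the square of the norm that Theorem \ref{thm:Completion} associates with $K$.

Take $x\in S_Y$, and $f\in S_{Y^*}$ with $f(x)=1$. The form $(1-\theta)|f|^2+\theta h$ belongs to $K$, so $N(x)\ge1-\theta$. Next, consider the form
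\[
u(y)=\frac{|f(y)|^2}{1-8\theta}+\frac{D}{8\theta}\,h\bigl(y-f(y)x\bigr).
\]
The triangle inequality and \eqref{eq:young} give $N_Y\le u$. Also $u\le(2+C/2)N_Y\le CN_Y$. Hence $u/C\in K$, and $N(x)\le u(x)=(1-8\theta)^{-1}$. We have shown that
\[
(1-D/C)\,N_Y\le N\le(1-8D/C)^{-1}N_Y,
\]
and the result follows.
\end{proof}

\bigskip

\section{Extension results}\label{sec:3}

We now turn to Theorem \ref{thm:Extension}. Let $V$, $C$, $\Gamma$, $d$ and $e$ be as in its statement, and put
\[
\theta=\frac{2}{\sqrt C}<\frac12,\qquad z=1-2\theta.
\]
Constant width allows us to split off any one direction while keeping the constant $C$ in the remaining ones.

\begin{fact}\label{fact}
Let $x\in S_V$, let $f\in S_{V^*}$ satisfy $f(x)=1$, and let $0<\lambda<1$. There is a form $h$ on $V$, invariant under translation by multiples of $x$, such that
\[
(1-\lambda)|f|^2+h\ \le\ N\ \le\ \frac{|f|^2}{\lambda}+Ch.
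\]
\end{fact}

\begin{proof}
Choose $k,k'\in\K_C(V)$ with $k(x)=1=Ck'(x)$. Then $Ck'-|f|^2$ and $Ck'-k$ are forms that vanish at $x$. By the Cauchy--Schwarz inequality, they are invariant under translation by multiples of $x$. So for $y\in\ker f$ and $t\in\F$,
\[
Ck'(tx+y)=|t|^2+Ck'(y),\qquad k(tx+y)=|t|^2+k(y).
\]
Define $h(tx+y)=(1-\lambda)k(y)+\lambda k'(y)$. Then
\[
(1-\lambda)|f|^2+h\le(1-\lambda)k+\lambda k'\le N.
\]
For the other inequality, the convexity of $N$ gives
\begin{align*}
N(tx+y)&\le\lambda N\Bigl(\frac t\lambda x+y\Bigr)+(1-\lambda)N(y)\\
&\le\lambda Ck'\Bigl(\frac t\lambda x+y\Bigr)+(1-\lambda)Ck(y)=\frac{|t|^2}{\lambda}+Ch(tx+y).\qedhere
\end{align*}
\end{proof}

The following lemma describes how two copies of $V$ will be linked. In each inequality, $N$ has coefficient $1$ on both sides, so that the inequalities telescope along a chain of copies.

\begin{lemma}\label{lem:edge}
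There are a linear map $T\colon V\to V$ with $Td=ze$, and definite forms $m_1,m_2$ on $V$, such that for all $a,b\in V$,
\begin{align}
N(a+Tb)+m_2(b)&\le Cm_1(a)+N(b),\label{eq:e1}\\
N(b)+m_1(a)&\le Cm_2(b)+N(a+Tb).\label{eq:e2}
\end{align}
\end{lemma}

\begin{proof}
Choose $f_1,f_2\in S_{V^*}$ with $f_1(e)=f_2(d)=1$. Apply Fact \ref{fact} to $(e,f_1,1-\theta)$ and to $(d,f_2,\theta)$. We get forms $h_1$ and $h_2$, with $h_1$ invariant under translation by multiples of $e$, such that
\begin{align}
\theta|f_1|^2+h_1&\le N\le\frac{|f_1|^2}{1-\theta}+Ch_1,\label{eq:h1}\\
(1-\theta)|f_2|^2+h_2&\le N\le\frac{|f_2|^2}{\theta}+Ch_2.\label{eq:h2}
\end{align}
Set
\[
Tb=zf_2(b)e,\qquad m_1=h_1+\frac\theta2|f_1|^2,\qquad m_2=h_2+\theta|f_2|^2.
\]
The upper bounds in \eqref{eq:h1} and \eqref{eq:h2} show that $m_1$ and $m_2$ are definite. Fix $a,b\in V$, and write $\alpha=f_1(a)$ and $\beta=f_2(b)$. Then $f_1(a+Tb)=\alpha+z\beta$ and $h_1(a+Tb)=h_1(a)$.

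\smallskip

We have $\frac1{\theta(1-\theta)}\le\frac2\theta=\frac{C\theta}2$ and $0<z\le(1-\theta)^2$. So by \eqref{eq:h1} and \eqref{eq:young},
\[
N(a+Tb)\le\frac{|\alpha|^2}{\theta(1-\theta)}+\frac{z^2|\beta|^2}{(1-\theta)^2}+Ch_1(a)\le Cm_1(a)+z|\beta|^2.
\]
By \eqref{eq:h2},
\[
z|\beta|^2+m_2(b)=(1-\theta)|\beta|^2+h_2(b)\le N(b).
\]
Adding these two inequalities gives \eqref{eq:e1}.

\smallskip

Since $\frac12|\alpha|^2\le|\alpha+z\beta|^2+|\beta|^2$, \eqref{eq:h1} gives
\[
m_1(a)\le h_1(a)+\theta|\alpha+z\beta|^2+\theta|\beta|^2\le N(a+Tb)+\theta|\beta|^2.
\]
Since $\frac1\theta+\theta\le\frac4\theta=C\theta$, \eqref{eq:h2} gives
\[
N(b)+\theta|\beta|^2\le\Bigl(\frac1\theta+\theta\Bigr)|\beta|^2+Ch_2(b)\le Cm_2(b).
\]
Adding these two inequalities gives \eqref{eq:e2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Extension}]
Let $\Gamma'=\Gamma*\langle s\rangle$. Consider the graph with vertex set $\Gamma'/\Gamma$ that has, for each $\gamma\in\Gamma'$, one edge joining $\gamma\Gamma$ to $\gamma s\Gamma$. This is a tree: it is the Bass--Serre tree of $\Gamma'$, seen as the HNN extension of $\Gamma$ over the trivial subgroup \cite[Chapter I]{Ser}. In particular, two adjacent vertices can be written as $\gamma\Gamma$ and $\gamma s\Gamma$ in exactly one order and for exactly one $\gamma$.

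Let $V'=\F[\Gamma']\otimes_{\F[\Gamma]}V$ be the algebraically induced representation. Thus $V'$ is the algebraic direct sum of the spaces $V_v$, $v\in\Gamma'/\Gamma$, where $V_{\gamma\Gamma}=\gamma V$. We have $V=V_o$ for the vertex $o=\Gamma$. Since $\Gamma$ acts isometrically, the formula $N_{\gamma\Gamma}(\gamma a)=N(a)$ defines a squared norm $N_v$ on each $V_v$. We will construct a $\Gamma'$-invariant $C$-bounded set of forms on $V'$ and then apply Theorem \ref{thm:Completion}.

\smallskip

\textit{The maps.} Take $T,m_1,m_2$ from Lemma \ref{lem:edge}. To each ordered pair $(v,w)$ of adjacent vertices we attach a linear map $T_{vw}\colon V_w\to V_v$ and a definite form $m_{vw}$ on $V_v$. If $v=\gamma\Gamma$ and $w=\gamma s\Gamma$, we put
\[
T_{vw}(\gamma sb)=\gamma Tb,\qquad T_{wv}=0,\qquad m_{vw}(\gamma a)=m_1(a),\qquad m_{wv}(\gamma sb)=m_2(b).
\]
For every ordered pair $(v,w)$ of adjacent vertices and all $a\in V_v$, $b\in V_w$, we then have
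\begin{equation}\label{eq:edge}
N_v(a+T_{vw}b)+m_{wv}(b)\le Cm_{vw}(a)+N_w(b+T_{wv}a).
\end{equation}
Indeed, this is \eqref{eq:e1} for one orientation of the edge and \eqref{eq:e2} for the other.

For arbitrary vertices $v$ and $p$, let $T_{vp}\colon V_p\to V_v$ be the composition of these maps along the geodesic from $p$ to $v$, with $T_{vv}$ the identity. For $x=\sum_px_p\in V'$, where $x_p\in V_p$, and for $w$ adjacent to $v$, define two vectors of $V_v$:
\[
P_vx=\sum_pT_{vp}x_p,\qquad x_{vw}=\sum_{p\text{ closer to }v\text{ than to }w}T_{vp}x_p.
\]
Then $P_vx=x_{vw}+T_{vw}x_{wv}$. Taking $a=x_{vw}$ and $b=x_{wv}$ in \eqref{eq:edge}, we get
\begin{equation}\label{eq:tele}
N_v(P_vx)+m_{wv}(x_{wv})\le Cm_{vw}(x_{vw})+N_w(P_wx).
\end{equation}

\smallskip

\textit{The forms.} For each vertex $r$, put
\[
R_r(x)=\sum_{(v,w)}m_{vw}(x_{vw}),
\]
where the sum runs over the ordered pairs of adjacent vertices such that $w$ is closer to $r$ than $v$ is. A term can be nonzero only if $v$ lies on a geodesic from $r$ to the finite support of $x$. So the sum is finite, and $R_r$ is a form. Let
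\[
K'=\bigl\{k\circ P_r+R_r\ \big|\ r\in\Gamma'/\Gamma,\ k\in\K_C(V_r)\bigr\}.
\]
For $\gamma\in\Gamma'$ we have $P_{\gamma r}\gamma=\gamma P_r$ and $R_{\gamma r}\circ\gamma=R_r$. Hence $K'$ is $\Gamma'$-invariant.

On $V_r$, the form $k\circ P_r+R_r$ coincides with $k$. If $x\notin V_r$, let $v$ be a vertex of the support of $x$ at maximal distance from $r$, and let $w$ be its neighbour towards $r$. Then $x_{vw}=x_v\neq0$, so $R_r(x)>0$. Thus all the forms in $K'$ are definite.

To see that $K'$ is $C$-bounded, fix $x\in V'$ and two vertices $r,r'$, joined by the geodesic $r=v_0,v_1,\dots,v_n=r'$. An edge outside this geodesic contributes the same term to $R_r(x)$ and to $R_{r'}(x)$. Calling $S\ge0$ the sum of these common terms, we have
\[
R_r(x)=S+\sum_{i<n}m_{v_{i+1}v_i}(x_{v_{i+1}v_i}),\qquad
R_{r'}(x)=S+\sum_{i<n}m_{v_iv_{i+1}}(x_{v_iv_{i+1}}).
\]
Add the inequalities \eqref{eq:tele} for the pairs $(v,w)=(v_i,v_{i+1})$, $i<n$. The terms $N_{v_i}(P_{v_i}x)$ with $0<i<n$ cancel. Since $S\le CS$, we obtain
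\[
N_r(P_rx)+R_r(x)\le N_{r'}(P_{r'}x)+CR_{r'}(x).
\]
If $k\in\K_C(V_r)$ and $k'\in\K_C(V_{r'})$, then $k\le N_r$ and $N_{r'}\le Ck'$. Therefore
\[
k\circ P_r+R_r\le C\,(k'\circ P_{r'}+R_{r'}).
\]

\smallskip

\textit{The norm.} Applied to $K'$, Theorem \ref{thm:Completion} gives a $\Gamma'$-invariant norm of constant width $C$ on $V'$. Its square $N'$ satisfies
\begin{equation}\label{eq:last}
k\circ P_o+R_o\le N'\le C\,(k\circ P_o+R_o)\qquad\text{for all }k\in\K_C(V).
\end{equation}
For $x\in V$, this reads $k(x)\le N'(x)\le Ck(x)$. As $V$ has constant width $C$, it follows that $N'(x)=N(x)$. So $V'$ contains $V$ isometrically. It is spanned by countably many isometric copies of $V$, and hence is separable.

The map $P=P_o$ is a projection onto $V$ that commutes with $\Gamma$. By \eqref{eq:last},
\[
N(Px)=\max_{k\in\K_C(V)}k(Px)\le N'(x)\qquad(x\in V'),
\]
so $\|P\|=1$. Finally, $P(sd)=Td=ze$.
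\end{proof}

\bigskip

\section{Maximal norms on the Hilbert space}\label{sec:4}

It remains to prove Theorem \ref{thm:Main} and Corollary \ref{cor:Answer}. We first explain why large orbits make Zorn's lemma applicable. Part (a) below is a quantitative form of the standard observation that a convex-transitive norm is determined, up to a scalar, by its isometry group (see \cite{Cow}).

\begin{proposition}\label{prop:Zorn}
Let $Z$ be a Banach space, $G_0\le\Iso(Z)$ and $z>0$. Suppose that $\cconv(G_0x)\supseteq zB_Z$ for every $x\in S_Z$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every equivalent $G_0$-invariant norm $\tn{\cdot}$ satisfies $z\tn{y}\le\tn{x}$ for all $x,y\in S_Z$.
\item If $G_0\le G\le\GL(Z)$ and $G$ is bounded, then $\|g\|\le1/z$ for all $g\in G$.
\item $G_0$ is contained in a maximal bounded subgroup of $\GL(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The $\tn{\cdot}$-ball of radius $\tn{x}$ is closed and convex and contains $G_0x$. So it contains $zy$.

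(b) Let $\tn{\cdot}$ be an equivalent $G$-invariant norm, and let $g\in G$ and $y\in S_Z$. Applying (a) with $x=gy/\|gy\|$ gives $z\tn{y}\le\tn{y}/\|gy\|$, that is, $\|gy\|\le1/z$.

(c) By (b), the union of a chain of bounded groups containing $G_0$ is bounded. So Zorn's lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Choose $0<\delta<\varepsilon$. Then take $C>16$ so large that Corollary \ref{cor:Approx} applies to $Y$ and $\delta$, and that $z=1-4/\sqrt C$ satisfies
\[
z^2\ge1-\varepsilon\qquad\text{and}\qquad\frac{1+\delta}{z}\le1+\varepsilon.
\]
Let $V_0$ be the space $Y$ with the norm given by that corollary, and let $\Gamma_0=\Gamma$.

\smallskip

Given $V_n$, $\Gamma_n$ and a pair $(d_n,e_n)$ of unit vectors of $V_n$, Theorem \ref{thm:Extension} produces a separable space $V_{n+1}\supseteq V_n$ of constant width $C$, an isometric action of $\Gamma_{n+1}=\Gamma_n*\langle s_n\rangle$ on it, and a norm-one projection $P_n\colon V_{n+1}\to V_n$ that commutes with $\Gamma_n$ and satisfies $P_n(s_nd_n)=ze_n$. As soon as $V_m$ is built, we fix a countable dense set $D_m\subseteq S_{V_m}\times S_{V_m}$. By a diagonal enumeration, we choose the pairs $(d_n,e_n)\in\bigcup_{m\le n}D_m$ so that every element of $\bigcup_mD_m$ occurs infinitely often.

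\smallskip

Let $(Z,\|\cdot\|)$ be the completion of $\bigcup_nV_n$. It is separable, and it is infinite-dimensional because $V_1$ is. Pick $k_n\in\K_C(V_n)$ for each $n$. The pointwise limit of the $k_n$ along a free ultrafilter belongs to $\K_C(\bigcup_nV_n)$, so $Z$ is isomorphic to $\ell_2$. The group $\bigcup_n\Gamma_n$ acts on $Z$ by isometries; let $G_0\le\Iso(Z)$ be its image. For fixed $n$, the compositions $P_nP_{n+1}\cdots P_m$, $m\ge n$, extend one another and define a norm-one projection $Q_n$ of $Z$ onto $\overline{V_n}$. We have $Q_pQ_n=Q_p$ for $p\le n$, and $Q_nx\to x$ for every $x\in Z$.

\smallskip

We claim that
\begin{equation}\label{eq:orbit}
\cconv(G_0x)\supseteq zB_Z\qquad\text{for every }x\in S_Z.
\end{equation}
Let $(d,e)\in D_m$, and let $I$ be the infinite set of those $n$ for which $(d_n,e_n)=(d,e)$. If $m\le p\le n$ and $n\in I$, then
\[
Q_p(s_nd)=Q_pQ_n(s_nd)=Q_p(ze)=ze.
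\]
As $Z$ is reflexive, the sequence $(s_nd)_{n\in I}$ has a weak cluster point $w$, which lies in $\cconv(G_0d)$. It satisfies $Q_pw=ze$ for all $p\ge m$, so $w=ze$. The pairs $(d,e)$ are dense in $S_Z\times S_Z$ and $G_0$ consists of isometries. Hence $zy\in\cconv(G_0x)$ for all $x,y\in S_Z$, and \eqref{eq:orbit} follows by convexity.

\smallskip

By Proposition \ref{prop:Zorn}, the group $G_0$ lies in a maximal bounded subgroup $G$ of $\GL(Z)$, and the norm $\tn{x}=\sup_{g\in G}\|gx\|$ satisfies
\begin{equation}\label{eq:equiv}
\|x\|\le\tn{x}\le\|x\|/z.
\end{equation}
Let $X=(Z,\tn{\cdot})$. The bounded group $\Iso(X)$ contains $G$, so it equals $G$. This proves (i). If $x\in S_X$, then $\|x\|\ge z$, so \eqref{eq:orbit} and \eqref{eq:equiv} give
\[
\cconv(Gx)\supseteq z^2B_Z\supseteq z^2B_X\supseteq(1-\varepsilon)B_X.
\]
This proves (ii). For (iii), take the inclusion $j\colon Y=V_0\to X$, the action $\rho$ of $\Gamma_0$ on $X$, and the projection $Q_0$, which commutes with this action. The norm estimates follow from \eqref{eq:equiv} and the choice of $\delta$ and $C$.
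\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Answer}]
Let $X_n$ be the space given by Theorem \ref{thm:Main} for $Y=\ell_1^n$, the trivial group, and $\varepsilon=1/2$. We regard it as $\ell_2$ with an equivalent maximal norm. Let $\Delta$ denote the multiplicative Banach--Mazur distance. Since $\Delta(\ell_1^n,\ell_2^n)=\sqrt n$, we have
\begin{equation}\label{eq:dist}
\tfrac49\sqrt n\le\Delta(X_n,\ell_2)<\infty.
\end{equation}
So the norm of $X_n$ is not Euclidean when $n\ge6$.

Suppose that $A\in\GL(\ell_2)$ satisfies $A\Iso(X_n)A^{-1}=\Iso(X_m)$. Then $x\mapsto\|Ax\|_{X_m}$ is an equivalent $\Iso(X_n)$-invariant norm on $X_n$, and Proposition \ref{prop:Zorn}(a) gives $\Delta(X_n,X_m)\le2$. By \eqref{eq:dist}, for each $n$ this can hold for only finitely many $m$. The maximal bounded subgroups $\Iso(X_n)$ therefore fall into infinitely many conjugacy classes.
\end{proof}

\end{document}
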